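\documentclass[12pt,leqno]{article}
\usepackage{amssymb,amsmath}
\newcommand{\db}{\overline{\partial}}
\newcommand{\Int}{\operatorname{Int}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\PP}{\mathcal P}
\newcommand{\ip}{\,\lrcorner\,}
\newcommand{\hd}[1]{\bigskip\noindent{\bf #1}}

\begin{document}
\title{How embeddability of CR-manifolds crosses a complex cobordism}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

Let $X$ be a compact complex surface with a strictly pseudoconvex end $M_0$ and a strictly pseudoconcave end $M_1$. Embeddability always passes from $M_1$ to $M_0$. It passes back when $X$ is a strict cobordism, and there are examples where it does not pass back. This leaves two questions. For which $X$ can one rely on the embeddability of $M_1$? When $M_1$ is not embeddable, does it restrict $M_0$ at all?

We answer the first question for every $X$ without compact curves: the pseudoconcave end is stably embeddable only if $X$ is strict. We answer the second for every $X$. There is a finite number $\nu(M)\ge 0$, attached to each CR-manifold $M$, which vanishes exactly when $M$ is embeddable and which cannot increase from the pseudoconcave end to the pseudoconvex end. If it is positive, it strictly decreases.

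Our CR-manifolds are smooth, compact, three dimensional and strictly pseudoconvex (SPCR-3-manifolds). Such a manifold $M$ carries a contact plane field $H$ with a complex structure $J$. Contact forms $\theta$ are chosen with $d\theta(e,Je)>0$ for $0\ne e\in H$, and $M$ is oriented by $\theta\wedge d\theta$. Distances between CR-structures are distances between the line bundles $T^{0,1}M$.

\hd{Definition} $M$ is embeddable if finitely many smooth CR-functions embed it in some $\mathbb C^N$.

\bigskip

By [Bou74], [Ko86], [HaLa75] and resolution of singularities, embeddability is equivalent to each of two conditions: $\db_b$ has closed range in $L^2$; $M$ is the strictly pseudoconvex boundary of a compact complex surface. Every CR-function on the boundary of such a surface extends holomorphically to it [KoRo65].

\hd{Definition} A complex cobordism is a compact connected complex surface $X$, smooth up to the boundary, with $\partial X=M_0\amalg M_1$, where $M_0\neq\emptyset$ is strictly pseudoconvex and $M_1$ is strictly pseudoconcave. We write $M_1\prec M_0$ if such an $X$ exists. The cobordism is strict if there is a smooth strictly plurisubharmonic function $\rho:X\to[0,1]$ having $M_1=\rho^{-1}(0)$ and $M_0=\rho^{-1}(1)$ as regular level sets.

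\bigskip

Epstein and Henkin [EpHe01] proved that one end of a strict cobordism is embeddable if and only if the other is. De Oliveira [DO01] showed that this fails for general cobordisms. He also gave one cobordism with embeddable ends whose pseudoconcave end stops being embeddable under a small deformation. Kasuya and Zuddas [KaZu20] then proved that any two connected contact 3-manifolds are the ends of some complex cobordism. So the contact structures of the ends impose no restriction.

Theorem 1 is the converse of the theorem of Epstein and Henkin. Suppose that $M_0$ is embeddable and that $X$ contains no compact curve. If $X$ is not strict, then it is a limit of cobordisms which coincide with $X$ near $M_0$ and whose pseudoconcave ends are not embeddable. The instability found in [DO01] is therefore present in every such $X$. The paper [DO01] ends by asking for a cobordism between two 3-spheres with only the pseudoconvex one fillable. The methods of [KaZu20] give examples with an overtwisted pseudoconcave end. In Corollary 1 the cobordism is $S^3\times[0,1]$, the pseudoconvex end is the round sphere, and the other end is as close to the round sphere as one wishes.

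Theorem 2 goes in the other direction and needs no hypothesis on $X$. The invariant $\nu$ measures the negative part of the CR Paneitz operator, and the theorem says that
$$\nu(M_0)\le\kappa^2\,\nu(M_1),\qquad \kappa=\kappa(X)<1 .$$
Since the factor never exceeds $1$, the inequality survives any degeneration of $X$. If the pseudoconcave ends of a sequence of cobordisms tend to an embeddable CR-manifold, then every limit of the pseudoconvex ends is embeddable (Corollary 2). This contains Epstein's theorem that embeddability is a closed condition [Ep13]. It also follows that the relation $\prec$ has no cycles through a non-embeddable manifold, and that the filling hypothesis in Kato's classification of surfaces with a global strictly pseudoconvex hypersurface [Ka79] always holds (Corollary 3).

The link between the Paneitz operator and embeddability is due to Chanillo, Chiu and Yang [CCY12], whose Bochner formula we use. Takeuchi [Ta20] proved that the operator is nonnegative on embeddable manifolds by integrating $dd^cU\wedge dd^cU$ over a filling, with $U$ harmonic. We use the same integral. What we add is a boundary problem at the pseudoconcave end which cancels the unfavorable boundary term and still obeys the maximum principle. The spectrum of the Paneitz operator on non-embeddable manifolds is studied in [HoTa26] and [Ta26].

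\bigskip\bigskip

\noindent{\bf SECTION 1}

\bigskip

In this section the two ends are connected. Up to and including Proposition 1 we assume that
\begin{center}
both ends are embeddable, $\Int X$ contains no compact curve, and $X$ is not strict.
\end{center}
Fill $M_1$ by a compact complex surface $\overline\Omega$ and put $W=X\cup\overline\Omega$. This is a complex surface with boundary $M_0$. Indeed, the CR-structure determines the infinite jet of the complex structure along $M_1$ up to a diffeomorphism, so the two structures fit together smoothly. Let $r\ge0$ be a strictly plurisubharmonic defining function of $M_1$ on a collar in $X$. For small $t>0$ the domain $\Omega_t=\Omega\cup\{r<t\}$ is strictly pseudoconvex. We fix a hermitian metric on $W$.

We recall the discs attached to a pseudoconcave hypersurface. Let $\delta$ be strictly plurisubharmonic near a point $x_0$, with $d\delta(x_0)\ne0$. In local coordinates choose a small $v(x)\ne0$ with $\partial\delta(v)=0$, and $v'(x)$ with $\partial\delta(v')=-\frac12\sum\delta_{jk}v_jv_k$, both smooth in $x$. By Taylor's formula the discs $\gamma_x(\zeta)=x+\zeta v(x)+\zeta^2v'(x)$ satisfy
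\begin{equation}\label{disc}
\delta(\gamma_x(\zeta))\ge\delta(x)+c|\zeta|^2,\qquad |\zeta|\le1,\quad c>0,
\end{equation}
for $x$ near $x_0$. After scaling $v$ down, each map $x\mapsto\gamma_x(\zeta)$ is $C^1$-close to the identity.

The first lemma gives a geometric meaning to the failure of strictness. There is a pseudoconcave region which enters $X$ through $M_1$ and stays away from $M_0$.

\hd{Lemma 1} For every sufficiently small $a>0$ there are an open set $V\Subset\Int W$, a smooth function $\delta$ on $V$ and a connected component $G\Subset V$ of $\{\delta>0\}\setminus\overline\Omega_a$ such that:

i) at the points of $\{\delta=0\}$, $\delta$ is strictly plurisubharmonic and $d\delta\neq0$;

ii) $G$ meets both $\Omega_{2a}$ and $W\setminus\overline\Omega_{6a}$.

\hd{Proof} We first find a nonempty closed subset $Z$ of $W\setminus\overline\Omega$, relatively compact in $\Int W$, with two properties. Its complement is locally pseudoconvex at the points of $Z$, and some neighborhood of $Z$ carries a smooth strictly plurisubharmonic function $\psi$.

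Suppose that an irreducible compact curve $C\subset W$ is not contained in $\Omega$. It meets $\overline\Omega$ by hypothesis. It does not lie in $\overline\Omega$, because a curve cannot touch a strictly pseudoconvex boundary from inside. Take $Z=C\setminus\overline\Omega$. This curve has no compact component, so it has a Stein neighborhood [Si76].

Suppose now that all compact curves lie in $\Omega$. By [Gr62], $\Int W$ is a proper modification of a Stein space, and the modification is an isomorphism outside these curves. So $\Int W$ carries a smooth plurisubharmonic function $\psi$ which is strictly plurisubharmonic outside $\Omega$. Let $K$ be the holomorphic hull of $\overline\Omega$ in $\Int W$ and take $Z=K\setminus\overline\Omega$. By Rossi's local maximum principle [Ro60], $Z$ is a local maximum set. In dimension two the complement of such a set is locally pseudoconvex [Sl86].

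We must check that this $Z$ is not empty. Let $r_0\le0$ be a strictly plurisubharmonic defining function of $M_0$, and let $b>0$ be small. If $K=\overline\Omega$, there are holomorphic functions $f_j$ and a small $\eta>0$ such that $\psi_1=\sum|f_j|^2-1+\eta\psi$ is negative on $\overline\Omega$ and larger than $1$ on the compact set $W\setminus(\Omega_b\cup\{r_0>-b/4\})$. On $\{0\le r\le b\}$ replace $\psi_1$ by a regularized maximum of $\psi_1$ and $r$. On $\{-b\le r_0\le-b/4\}$ replace it by a regularized maximum of $\psi_1$ and $A(r_0+b/2)$, with $A$ large, and continue by $A(r_0+b/2)$ up to $M_0$. The resulting function shows that $X$ is strict, contrary to our assumption.

Fix $p\in Z$ and take $a$ so small that $p\notin\overline\Omega_{6a}$. We patch local distance functions, as in [El75]. Choose finitely many coordinate unit balls $V_i$, centered on $Z$, such that $V=\bigcup\frac12V_i$ contains the compact set $Z\setminus\Omega_a$. We also require that the closure of $3V_i$ lies in its chart, in $\Int X$ and in the domain of $\psi$, and that $3V_i\setminus Z$ is pseudoconvex. Let $d_i$ be the euclidean distance to $Z$ in the $i$-th chart. By Oka's lemma $-\log d_i$ is plurisubharmonic on $V_i\setminus Z$. On the overlaps $|\log d_i-\log d_j|\le C$. Take $\tau_i\in C^\infty_c(V_i)$, equal to $C+1$ on $\frac12V_i$, and set
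$$\phi(x)=\max_{i:\ x\in V_i}\big(\tau_i(x)-\log d_i(x)\big)+A\psi(x),\qquad x\in V\setminus Z .$$
Near $\partial V_i$ the $i$-th term is not the largest. So for large $A$ the function $\phi$ is continuous and strictly plurisubharmonic, and $\phi=-\log\operatorname{dist}(\cdot,Z)+O(1)$. By [Ri68] we may assume that $\phi$ is smooth.

Let $m$ be a large regular value of $\phi$. Then $(Z\cup\{\phi\ge m\})\setminus\Omega_a$ is a compact subset of $V$. Let $\delta$ be a smooth nondecreasing function of $\phi$, equal to $\phi-m$ where $\phi\le m+1$ and to $2$ where $\phi\ge m+3$. Put $\delta=2$ on $Z\cap V$. Let $G$ be the component of $\{\delta>0\}\setminus\overline\Omega_a$ which contains $p$.

It remains to see that $G$ meets $\Omega_{2a}$. If not, $\partial G\subset\{\delta=0\}$, and by (\ref{disc}) every point of $\overline G$ is the center of a nonconstant holomorphic disc in $\overline G$. This is impossible at a point where $\psi|_{\overline G}$ is maximal. $\Box$

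\bigskip

Put $D=G\setminus\overline\Omega_{2a}$ and $w=e^{-1/\delta}$, and write $\|\cdot\|$ for the $L^2$ norm on $D$. The next estimate is of the kind introduced for pseudoconcave manifolds in [AnVe65].

\hd{Lemma 2} For every holomorphic vector bundle $F$ on $W$ there is a constant $C$ such that
\begin{equation}\label{est}
\|ws\|\le C\|w\,\db s\|,\qquad s\in C^\infty_c(D,F).
\end{equation}

\hd{Proof} Extend $s$ by zero to $G$. Near a point of the compact set $\Gamma=\partial G\setminus\Omega_{2a}\subset\{\delta=0\}$, trivialize $F$ and use the discs (\ref{disc}). For $x\in G$ they lie in $G$, their boundaries lie in a fixed compact subset of $G$, and $w(x)\le w(\gamma_x(\zeta))$. The Cauchy--Pompeiu formula gives
$$w|s|(x)\le C\int_{|\zeta|=1}|s|(\gamma_x(\zeta))\,|d\zeta|+C\int_{|\zeta|<1}(w|\db s|)(\gamma_x(\zeta))\,\frac{dA(\zeta)}{|\zeta|}.$$
Take $L^2$ norms in $x$ and apply Minkowski's inequality. After covering $\Gamma$ by finitely many such neighborhoods, we obtain a compact set $Q\subset G$ with
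$$\|ws\|\le C\big(\|w\,\db s\|+\|s\|_{L^2(Q)}\big).$$
Suppose that $\|ws_k\|=1$ and $\|w\,\db s_k\|\to0$. By ellipticity and Rellich's lemma, a subsequence converges in $L^2_{loc}(G)$ to a holomorphic section. This section vanishes on the nonempty open set $G\cap\Omega_{2a}$, hence on $G$. That contradicts the last inequality. $\Box$

\bigskip

We now deform the complex structure inside $G$. Deformations of pseudoconcave manifolds are usually constructed by a Nash--Moser scheme, as in [Ki79]. Here an ordinary contraction is enough, because the quadratic term decays like $w^2$ and this absorbs every loss of powers of $\delta$.

\hd{Proposition 1} Let $f$ be a nonconstant CR-function on $M_0$. There are integrable complex structures $J_k$ on $X$, converging in $C^\infty(X)$ to the given structure and equal to it near $M_0$, such that $f$ has no $J_k$-holomorphic extension to $\Int X$.

\hd{Proof} Extend $f$ holomorphically to $W$, and fix a small $a$. Let $\Theta=T^{1,0}W$ and $F=\Lambda^{1,0}\otimes\Lambda^{2,0}$. Integration pairs $F$-valued $(0,q)$-forms with $\Theta$-valued $(0,2-q)$-forms.

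\medskip

1) {\em The first order deformation.} Let $G_0$ be a component of $G\cap\Omega_{6a}$ which meets $\Omega_{2a}$. By Lemma 1, $G_0$ has a boundary point $q\in G\cap\partial\Omega_{6a}$. Take points $q_j\in G_0$ tending to $q$, with $df(q_j)\ne0$, outside the compact curves of $\Omega_{6a}$. By Cartan's Theorem B on the Stein reduction of $\Omega_{6a}$, there is a holomorphic 2-form $g$ on $\Omega_{6a}$ with $|df\otimes g|(q_j)\to\infty$. By the identity theorem on $G_0$,
\begin{equation}\label{noext}
\text{no holomorphic section of $F$ on $G$ equals $df\otimes g$ on $G\cap\Omega_{2a}$.}
\end{equation}

Take $\chi\in C^\infty_c(\Omega_{6a})$ equal to $1$ on $\Omega_{5a}$, and let $\lambda=\db\chi\wedge g$. This is a closed $(2,1)$-form supported in $\Omega_{6a}\setminus\Omega_{5a}$. Let $\mathcal H$ be the Hilbert space of $\db$-closed $\Theta$-valued $(0,1)$-forms $\mu$ on $D$ with $\|w^{-1}\mu\|<\infty$. We claim that the functional
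$$\ell(\mu)=\int_D\lambda\wedge(\mu\ip\partial f)$$
does not vanish identically on $\mathcal H$.

The space $\mathcal H$ is the annihilator of $\db C^\infty_c(D,F)$. So if $\ell=0$ on $\mathcal H$, there are $s_k\in C^\infty_c(D,F)$ with
$$\big\|w\big(\db s_k-\db(\chi\,df\otimes g)\big)\big\|\to0 .$$
By (\ref{est}) the $s_k$ converge in $L^2_{loc}(G)$ to a section $s$ which vanishes on $G\cap\Omega_{2a}$. Then $\chi\,df\otimes g-s$ is holomorphic on $G$, contrary to (\ref{noext}). This proves the claim.

Let $\mu_1\in\mathcal H$ represent $\ell$ by the Riesz theorem, so that $\ell(\mu_1)\neq0$. Since $\lambda$ is closed, $\ell$ vanishes on $\db C^\infty_c(D,\Theta)$. Hence $\db^*(w^{-2}\mu_1)=0$, where $\db^*$ is the formal adjoint.

\medskip

2) {\em The integrable deformation.} Let $\beta$ be a $\Theta$-valued $(0,2)$-form on $D$ with $\|w^{-1}\beta\|<\infty$. By (\ref{est}) and the Hahn--Banach theorem, $\db\mu=\beta$ has a solution with $\|w^{-1}\mu\|\le C\|w^{-1}\beta\|$. The solution of least norm, $S\beta$, is linear in $\beta$ and satisfies $\db^*(w^{-2}S\beta)=0$.

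For $x\in G\setminus\Omega_{3a}$ let $B_x$ be the ball with center $x$ and radius $c\,\delta(x)^2$. If $c$ is small, then $2B_x\subset D$, and on $2B_x$ the functions $\delta$ and $w$ are uniformly comparable to their values at $x$. When $B_x$ is rescaled to unit size, $(\db,\ w^2\db^*w^{-2})$ becomes a uniformly elliptic first order system. Its coefficients are bounded in every $C^k$, uniformly in $x$. Let $|\cdot|_{k,x}$ be the $C^{k,1/2}$ norm of the coefficients of a form on the rescaled $B_x$.

Let $\mathcal Y$ be the Banach space of the forms $\beta$ which vanish on $D\cap\Omega_{3a}$ and have
$$\|\beta\|_{\mathcal Y}=\sup_x\ w(x)^{-1}|\beta|_{0,x}<\infty .$$
Then $\|w^{-1}\beta\|\le C\|\beta\|_{\mathcal Y}$. The volume of $B_x$ is of order $\delta(x)^8$, so the interior Schauder estimate gives
\begin{equation}\label{sch}
|S\beta|_{1,x}\le C\,\delta(x)^{-4}w(x)\,\|\beta\|_{\mathcal Y},\qquad |\mu_1|_{1,x}\le C\,\delta(x)^{-4}w(x).
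\end{equation}

Let $\eta$ be a smooth function on $W$ which vanishes near $\overline\Omega_{3a}$ and equals $1$ near $X_a=W\setminus\Omega_{4a}$. The bracket of $\Theta$-valued forms contains one derivative, so
$$|\eta[\mu,\mu']|_{0,x}\le C\,\delta(x)^{-2}|\mu|_{1,x}|\mu'|_{1,x}.$$
The function $\delta^{-10}w$ is bounded. By (\ref{sch}), for small $\epsilon>0$ the map
$$\beta\longmapsto\tfrac12\,\eta\,[\epsilon\mu_1+S\beta,\ \epsilon\mu_1+S\beta]$$
is therefore a contraction of a ball of radius $O(\epsilon^2)$ in $\mathcal Y$. Let $\beta_\epsilon$ be its fixed point and put $\mu_\epsilon=\epsilon\mu_1+S\beta_\epsilon$. Then
\begin{equation}\label{mc}
\db\mu_\epsilon=\tfrac12\eta[\mu_\epsilon,\mu_\epsilon],\qquad \db^*(w^{-2}\mu_\epsilon)=0,\qquad \|w^{-1}(\mu_\epsilon-\epsilon\mu_1)\|=O(\epsilon^2).
\end{equation}

On a rescaled ball, regard the first two equations as a homogeneous linear system for $\mu_\epsilon$ whose coefficients depend on $\mu_\epsilon$. It is elliptic because $\mu_\epsilon$ is uniformly small. Repeated use of the Schauder estimate gives
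$$|\nabla^k\mu_\epsilon|\le C_k\,\epsilon\,\delta^{-4-2k}w\quad\text{on } G\setminus\Omega_{3a},\quad k\ge0 .$$
So $\mu_\epsilon$, extended by zero, is smooth on $X_a$, vanishes near $M_0$, and tends to $0$ in $C^\infty(X_a)$. By (\ref{mc}) it defines an integrable complex structure $J^\epsilon$ on $X_a$. The $J^\epsilon$-holomorphic functions are the solutions of $\db h=\mu_\epsilon\ip\partial h$. For small $\epsilon$, $(X_a,J^\epsilon)$ is a complex cobordism.

\medskip

3) {\em The function $f$ does not extend.} Suppose that $f|_{M_0}$ has a $J^\epsilon$-holomorphic extension $f_\epsilon$ to $\Int X_a$ for a sequence $\epsilon\to0$. By uniqueness at the boundary, $f_\epsilon=f$ on a fixed collar of $M_0$. The hypersurfaces $\partial\Omega_t$ with $t$ slightly larger than $4a$ are pseudoconcave for $J^\epsilon$, as seen from $W\setminus\Omega_t$. So the maximum principle and (\ref{disc}) give $|f_\epsilon|\le\max_{M_0}|f|$. By elliptic estimates a subsequence converges in $C^1_{loc}(\Int X_a)$ to a holomorphic function, which must be $f$.

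The form $\lambda$ is closed, of type $(2,1)$, and compactly supported in $\Int X_a$. Therefore
$$0=\int\lambda\wedge\db f_\epsilon=\int\lambda\wedge(\mu_\epsilon\ip\partial f_\epsilon)=\epsilon\,\ell(\mu_1)+o(\epsilon).$$
This contradicts $\ell(\mu_1)\ne0$. So $f$ does not extend for any sufficiently small $\epsilon$.

Finally, there are diffeomorphisms $X\to X_a$, equal to the identity near $M_0$, which tend to the identity in $C^\infty$ as $a\to0$. Let $a\to0$, choose $\epsilon$ small enough for each $a$, and pull $J^\epsilon$ back to $X$. $\Box$

\hd{Theorem 1} Let $X$ be a complex cobordism whose pseudoconvex end $M_0$ is embeddable and whose interior contains no compact curve. The following are equivalent.

i) $X$ is strict.

ii) Every integrable complex structure on $X$ which is sufficiently $C^\infty$-close to the given one, and has an embeddable pseudoconvex end, has an embeddable pseudoconcave end.

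iii) Every integrable complex structure on $X$ which is sufficiently $C^\infty$-close to the given one, and equal to it near $M_0$, has an embeddable pseudoconcave end.

\hd{Proof} A strictly plurisubharmonic function remains so for nearby complex structures. So i) implies ii) by the theorem of Epstein and Henkin, and ii) plainly implies iii).

Suppose that $X$ is not strict. If $M_1$ is not embeddable, then iii) fails for the given structure. Otherwise take a nonconstant CR-function $f$ on $M_0$ and the structures $J_k$ of Proposition 1. If the pseudoconcave end of $(X,J_k)$ were embeddable, we could fill it, and $f$ would extend by [KoRo65]. So iii) fails again. $\Box$

\hd{Corollary 1} There are complex cobordisms diffeomorphic to $S^3\times[0,1]$ whose pseudoconvex end is the round sphere, and whose pseudoconcave ends are not embeddable and converge in $C^\infty$ to the round sphere.

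\hd{Proof} Wold [Wo08] constructed an injective holomorphic map $\Phi:\mathbb C^2\to\mathbb C^2$ whose image is not a Runge domain. By the Oka--Weil theorem there is a round ball $B$ such that $\Phi(\overline B)$ is not polynomially convex. Let $B'$ be a round ball containing $\Phi(\overline B)$, and put $X=\overline{B'}\setminus\Phi(B)$. Both ends are CR-equivalent to the round sphere, and $X\simeq S^3\times[0,1]$ by the disc theorem.

If $X$ were strict, the function $\rho$, extended by zero, would be plurisubharmonic on $B'$ with $\{\rho\le0\}=\Phi(\overline B)$. This set would then be polynomially convex. So $X$ is not strict, and Theorem 1 applies. $\Box$

\bigskip\bigskip

\noindent{\bf SECTION 2}

\bigskip

We turn to the invariant. From now on CR-manifolds may be disconnected, and we write $d^cU=-dU\circ J$.

Let $u$ be a smooth real function on an SPCR-3-manifold $M$. There is exactly one 1-form $\alpha_u$ on $M$ with
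$$\alpha_u|_H=-du\circ J,\qquad d\alpha_u|_H=0,$$
because adding $h\theta$ to a 1-form adds $h\,d\theta|_H$ to the restriction of its differential. Put
$$\PP_M(u)=-\int_M\alpha_u\wedge d\alpha_u .$$
By [Ta20], $\PP_M(u)=4\int_Mu\,Pu\ \theta\wedge d\theta$, where $P$ is the CR Paneitz operator.

\hd{Definition} With $\osc u=\max u-\min u$, let
$$\nu(M)=\sup\{-\PP_M(u):\ u\in C^\infty(M,\mathbb R),\ \osc u\le1\}.$$

\bigskip

This number is nonnegative, depends only on the CR-structure, and is additive over components.

Suppose that $M$ is a boundary component of an almost complex 4-manifold $Y$, with the induced CR-structure. For a smooth real function $U$ on $Y$, define a function $bU$ on $M$ by
$$dd^cU|_H=(bU)\,d\theta|_H .$$
With $u=U|_M$, the restriction of $d^cU$ to $M$ is $\alpha_u+(bU)\theta$. Since $\theta\wedge d\alpha_u=0$, the cross terms integrate to zero, and
\begin{equation}\label{bd}
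\int_Md^cU\wedge dd^cU=-\PP_M(u)+\int_M(bU)^2\,\theta\wedge d\theta .
\end{equation}
The contact orientation is the boundary orientation on a pseudoconvex end, and the opposite one on a pseudoconcave end.

Let $\omega$ be any hermitian form on $Y$ and put $LU=dd^cU\wedge\omega/\omega^2$. This operator is elliptic and has no term of order zero. If $LU=0$, the $(1,1)$-part of $dd^cU$ is primitive, hence anti-self-dual. The remaining part has norm at most $C|N||dU|$, where $N$ is the Nijenhuis tensor. Therefore
\begin{equation}\label{sign}
dd^cU\wedge dd^cU\le\big(C|N|^2|dU|^2-|(dd^cU)^{1,1}|^2\big)\,dV\qquad\text{if } LU=0,
\end{equation}
with equality when $N=0$.

The next proposition collects what we need about $\nu$. In iv), the vanishing on embeddable manifolds is the theorem of [Ta20]. The converse is proved in [CCY12] when the CR Yamabe constant is positive, and we include a short argument which does without that hypothesis.

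\hd{Proposition 2} i) $\nu(M)<\infty$.

ii) $\nu$ is lower semicontinuous in the $C^2$ topology on CR-structures.

iii) If $M_*$ is embeddable, there is a constant $C$ such that $\nu(M)\le C\epsilon^2$ for every CR-structure $M$ at sufficiently small $C^3$ distance $\epsilon$ from $M_*$.

iv) $\nu(M)=0$ if and only if $M$ is embeddable.

\hd{Proof} For fixed $u$, the number $\PP_M(u)$ depends continuously on the 2-jet of the CR-structure. This proves ii).

Any almost complex structure near $M$ can be corrected so that $N=0$ along $M$, without changing it on $M$. Let $r$ be a defining function and deform by a Beltrami coefficient $r\sigma$. Along $M$ this changes the integrability tensor, a vector-valued $(0,2)$-form, by $\db r\wedge\sigma$ up to sign. In complex dimension two every such form can be written in this way.

To prove i), put such a structure on a collar $Y=M\times[-1,0]$, with $M\times\{0\}$ as pseudoconvex end. Given $0\le u\le1$, solve $LU=0$ with $U=u$ on $M\times\{0\}$ and $U=0$ on $M\times\{-1\}$. Then $0\le U\le1$. By elliptic estimates, $U$ is bounded in $C^2$ near $M\times\{-1\}$, and $|dU|\le C/\operatorname{dist}(\cdot,M\times\{0\})$, with constants independent of $u$. Since $N$ vanishes on $M\times\{0\}$, the product $|N||dU|$ is bounded. Now (\ref{bd}), (\ref{sign}) and Stokes' theorem give $-\PP_M(u)\le C$.

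For iii), let $Y$ be a complex surface bounded by $M_*$. Extend the CR-structure $M$ to an almost complex structure on $Y$ at $C^3$ distance $O(\epsilon)$ from the given one, and correct it as above. The result is at $C^2$ distance $O(\epsilon)$ from the given structure, and $|N|\le C\epsilon\operatorname{dist}(\cdot,\partial Y)$. Let $\omega$ be the $(1,1)$-part of a fixed hermitian form on $Y$. The operators $L$ are then uniformly elliptic, with coefficients bounded in $C^1$. For the solution of $LU=0$ with boundary values $0\le u\le1$ we get $|N||dU|\le C\epsilon$. Hence
$$-\PP_M(u)\le\int_Ydd^cU\wedge dd^cU\le C\epsilon^2 .$$

Taking $\epsilon=0$ proves one half of iv). For the other half we use the Bochner formula of [CCY12]. For a smooth complex function $f$, in a unitary frame and with Tanaka--Webster derivatives and curvature $R$, it reads
$$\tfrac14\big(\PP_M(\operatorname{Re}f)+\PP_M(\operatorname{Im}f)\big)=\int_M\big(2|f_{\bar11}|^2-|f_{\bar1\bar1}|^2-R|f_{\bar1}|^2\big)\,\theta\wedge d\theta .$$
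By [BuEp90, Theorem 1.3], the positive spectrum of $\db_b^*\db_b$ consists of isolated eigenvalues with smooth eigenfunctions. If $M$ is not embeddable, then $\db_b$ does not have closed range, so there are distinct positive eigenvalues $\lambda_j\to0$. Normalize eigenfunctions $f^j$ so that the forms $\sigma^j=\db_bf^j$ are orthonormal. Then $\|f^j_{\bar11}\|^2=\lambda_j$.

If $\nu(M)=0$, the Bochner formula shows that $\|f^j_{\bar1\bar1}\|$ is bounded too. So both horizontal derivatives of $\sigma^j$ are bounded in $L^2$. By H\"ormander's subelliptic estimate the $\sigma^j$ are bounded in $H^{1/2}$. An orthonormal sequence cannot have this property, by Rellich's lemma. $\Box$

\bigskip\bigskip

\noindent{\bf SECTION 3}

\bigskip

Let $X$ be any complex cobordism. In Stokes' theorem the last term of (\ref{bd}) has a favorable sign on $M_0$ and an unfavorable sign on $M_1$. We therefore impose $bU=0$ on $M_1$. This is a second order boundary condition of the type studied by Ventcel' [Ve59], and pseudoconcavity is what gives it a maximum principle.

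\hd{Lemma 3} For every smooth real function $u$ on $M_0$ there is exactly one $U\in C^\infty(X)$ with
$$LU=0\ \text{ in }X,\qquad U=u\ \text{ on }M_0,\qquad bU=0\ \text{ on }M_1 .$$
It satisfies $\min u\le U\le\max u$. There is a constant $\kappa<1$, independent of $u$, such that $\osc(U|_{M_1})\le\kappa\osc u$.

\hd{Proof} Let $e_1$, $e_2=Je_1$ be a local frame of $H$ on $M_1$ with $d\theta(e_1,e_2)=1$. Evaluating $dd^cU$ on this frame gives
\begin{equation}\label{went}
bU=e_1e_1U+e_2e_2U+nU,\qquad n=J[e_1,e_2].
\end{equation}
Let $r\geq 0$ be a defining function of $M_1$. Pseudoconcavity says that $br>0$, and $br=nr$. So $n$ is transverse to $M_1$ and points into $X$.

Suppose that $U$ is nonconstant, of class $C^2$, and satisfies $LU=0$ and $bU=0$ on $M_1$. At a maximum point on $M_1$ we would have $e_ie_iU\le0$, and $nU<0$ by Hopf's lemma. This contradicts (\ref{went}). The same holds for minima. So the extrema of $U$ lie on $M_0$, which gives uniqueness and the bounds on $U$.

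Let $M'\subset\Int X$ be the inner boundary of a collar of $M_1$. The same argument on the collar gives $\osc(U|_{M_1})\le\osc(U|_{M'})$. Suppose that $0\le u\le1$. Since $\Int X$ is connected, Harnack's inequality gives $\min_{M'}U\ge c\max_{M'}U$ with $c>0$ independent of $u$. So we can take $\kappa=1-c$.

To prove existence, let $\tilde v$ be the solution of $L\tilde v=0$ with boundary values $v$ on $M_1$ and $0$ on $M_0$, and put $Av=-b\tilde v$. After subtracting a solution of the Dirichlet problem, it is enough to show that $A$ maps $C^\infty(M_1)$ onto itself. By (\ref{went}) and a partition of unity,
$$A=\sum_jY_j^*Y_j+\Lambda,$$
where the $Y_j$ are real vector fields on $M_1$. The operator $\Lambda$ is a positive multiple of the Dirichlet-to-Neumann operator, plus a real vector field, plus an operator of order zero. So it is a pseudodifferential operator of order one whose principal symbol has positive real part.

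Conjugating $A$ by an invertible elliptic scalar operator of order $s$ changes it by $\sum R_jY_j+R_0$, with $R_j$ of order zero. These terms are absorbed by $\sum\|Y_jv\|^2$ and a multiple of $\|v\|^2$. G\aa rding's inequality then gives, in Sobolev norms and for every real $s$,
$$\operatorname{Re}\langle Av,v\rangle_s\ge c_s\|v\|^2_{s+1/2}-C_s\|v\|_s^2 .$$
The same holds for $A^*$. Consequently, for each $t$ and all large $\lambda$,
$$\|v\|_{t+1}\le C\|(A+\lambda)v\|_t,\qquad \|v\|_{t+1}\le C\|(A^*+\lambda)v\|_t .$$

Fix $s\ge5$ and a large $\lambda$. The second estimate, with $t=-s-1$, shows by duality that $(A+\lambda)v=g$ has a solution in $H^{s+1}$ for each $g\in H^s$. The first, with $t=s-1$, shows that this solution is unique. Thus $(A+\lambda)^{-1}$ is a compact operator on $H^s$. The maximum principle shows that $A$ is injective on $H^s$. By the Fredholm alternative, $Av=g$ has a unique solution in $H^s$. Since $s$ is arbitrary, $v$ is smooth when $g$ is. $\Box$

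\hd{Theorem 2} Let $X$ be a complex cobordism with pseudoconvex end $M_0$ and pseudoconcave end $M_1$. For $u$ and $U$ as in Lemma 3,
\begin{equation}\label{main}
\PP_{M_0}(u)=\PP_{M_1}(U|_{M_1})+\int_X|dd^cU|^2\,dV+\int_{M_0}(bU)^2\,\theta\wedge d\theta .
\end{equation}
In particular there is a constant $\kappa=\kappa(X)<1$ such that
$$\nu(M_0)\le\kappa^2\,\nu(M_1).$$

\hd{Proof} By (\ref{sign}) with $N=0$, and by Stokes' theorem,
$$-\int_X|dd^cU|^2\,dV=\int_{M_0}d^cU\wedge dd^cU-\int_{M_1}d^cU\wedge dd^cU .$$
Insert (\ref{bd}) at both ends and use $bU=0$ on $M_1$. This gives (\ref{main}). If $\osc u\le1$, then $\osc(U|_{M_1})\le\kappa$, and so
$$-\PP_{M_0}(u)\le-\PP_{M_1}(U|_{M_1})\le\kappa^2\nu(M_1).\qquad\Box$$

\bigskip

In the next corollary nothing is assumed about the cobordisms themselves. Their topology may be unbounded, they need not be K\"ahler, and they may contain positive curves, as those of [DO01] do.

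\hd{Corollary 2} Let $M_1^k\prec M_0^k$ for $k=1,2,\dots$. Suppose that $M_1^k\to M_1$ and $M_0^k\to M_0$ in $C^3$, where $M_1$ and $M_0$ are SPCR-3-manifolds. If $M_1$ is embeddable, then so is $M_0$.

\hd{Proof} By Theorem 2 and Proposition 2,
$$\nu(M_0)\le\liminf\nu(M_0^k)\le\liminf\nu(M_1^k)=0.\qquad\Box$$

\bigskip

Removing a small coordinate ball from a filling shows that $S^3\prec M$ for every connected embeddable $M$. So a connected SPCR-3-manifold is embeddable if and only if it is the pseudoconvex end of cobordisms whose pseudoconcave ends tend to the round sphere.

\hd{Corollary 3} i) If $M_1\prec M_0$ and $M_1$ is not embeddable, then $\nu(M_0)<\nu(M_1)$. If $M\prec M'\prec\dots\prec M$, then all these manifolds are embeddable.

ii) Every compact connected strictly pseudoconvex hypersurface in a compact complex surface is embeddable, whether or not it separates the surface.

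\hd{Proof} Part i) follows from Theorem 2, since $0<\nu<\infty$ on non-embeddable manifolds. For ii), the Levi form distinguishes the two sides of the hypersurface $M$. Cut the surface along $M$. We obtain either a piece with $M$ as its pseudoconvex boundary, or a cobordism $M\prec M$. $\Box$

\bigskip

Kato [Ka79] determined the compact surfaces which contain a non-separating real analytic strictly pseudoconvex hypersurface, assuming that the hypersurface bounds a Stein space with isolated singularities. By ii) this assumption is always satisfied.

\hd{Remark} Consider Rossi's non-embeddable spheres $S_t$, $0<t<1$, defined by $\overline Z+tZ$, where $\overline Z$ spans the round structure [Ro65]. They are the double covers of the level sets $|z|^2=(1+t^2)/2t$ in the quadric $z_1^2+z_2^2+z_3^2=1$. So $S_s\prec S_t$ when $t<s$. By Corollary 3 there is no complex cobordism $S_s\prec S_t$, of any topology, when $t\ge s$.

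Corollary 1 of [DO01] shows that a cobordism can have several pseudoconvex ends. Theorem 2 limits how many can be of a given non-embeddable type. If $k\geq 1$ components of $M_0$ are equivalent to a non-embeddable $M$, then $k<\nu(M_1)/\nu(M)$.

\hd{Remark} Theorem 1 does not cover cobordisms with compact curves in their interior, which are never strict. For them we expect stability to be equivalent to the holomorphic convexity of $\overline\Omega$ in $W$, but we have not proved this. The proof of Lemma 1 needs a strictly plurisubharmonic function near $Z$, and there is none if the hull contains such a curve. It would also be interesting to know how much of the relation $\prec$ is determined by the inequality (\ref{main}).

\end{document}
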